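\documentclass[oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\om}{\omega}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ev}{\mathrm{ev}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hamiltonian loops of Hofer norm zero]{Non-contractible Hamiltonian loops of Hofer norm zero on closed 4--manifolds}
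\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hofer's metric lifts to a pseudo-metric on the universal cover of the Hamiltonian group, and it is a long-standing question whether this lift is always non-degenerate. We show that it can be degenerate in dimension four, the lowest dimension in which this is possible. For every $n\geq 2$, the $n$--point blow-up of $T^2\times S^2$ carries a symplectic form and a Hamiltonian loop of infinite order that is homotopic to loops of arbitrarily small Hofer length. The loop comes from a sphere of K\"ahler structures and is supported in a Liouville domain. We detect it by means of the $J$--holomorphic tori of self-intersection one.
\end{abstract}

\maketitle

\section{Introduction}

Hofer's metric on the group $\Ham(M,\om)$ of Hamiltonian diffeomorphisms is non-degenerate. This was proved by Hofer \cite{Ho} for $\R^{2n}$ and by Lalonde and McDuff \cite{LM} in general. The same formula defines a bi-invariant pseudo-metric on the universal cover of $\Ham(M,\om)$, about which much less is known. An element at distance zero from the identity must lie in $\pi_1(\Ham(M,\om))$. So the question is whether a non-contractible Hamiltonian loop can be deformed to loops of arbitrarily small length. It goes back to Polterovich's study of the length spectrum \cite[\S 7.3]{Po}, and Polterovich and Shelukhin record it as open in \cite{PS}. Particular loops are known to have positive norm, for instance semifree circle actions, by McDuff and Slimowitz \cite{MSl}, and McDuff \cite{Mc2} derived lower bounds from the Seidel representation. However, Anjos and Leclercq \cite{AL} showed that this representation can have a kernel, even in dimension four. In this paper we show that the pseudo-metric is degenerate for certain closed 4--manifolds.

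Recall that the Hofer length of a loop generated by a Hamiltonian $H_t$ is
\[
\int_0^1\big(\max_M H_t-\min_M H_t\big)\,dt,
\]
and that the norm $\|\gamma\|$ of a loop $\gamma$ is the infimum of the lengths of the loops homotopic to $\gamma$ in $\Ham(M,\om)$. Let $M_n=(T^2\times S^2)\#\,n\,\overline{\CP}{}^2$. Our main result is the following.

\begin{thm}\label{main}
For every $n\geq 2$ there are a symplectic form $\om_n$ on $M_n$ and a loop $\gamma$ in $\Ham(M_n,\om_n)$ such that
\begin{enumerate}
\item $\|\gamma\|=0$;
\item $\gamma$ has infinite order in $\pi_1(\Symp(M_n,\om_n))$, and hence in $\pi_1(\Ham(M_n,\om_n))$;
\item $\gamma$ is contractible in $\Diff(M_n)$.
\end{enumerate}
In particular, Hofer's pseudo-metric on the universal cover of $\Ham(M_n,\om_n)$ is degenerate.
\end{thm}

There is no such example in dimension two. The Hamiltonian group of a closed surface of positive genus is simply connected, and the non-trivial loop of $S^2$ has positive norm \cite[Chapters 7 and 9]{Po}.

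The essential case is $n=2$. We regard $M=M_2$ as the two-point blow-up of the non-trivial $S^2$--bundle over $T^2$. Then $H_2(M;\Z)$ has a basis $S,F,E_1,E_2$, where $S$ is a section with $S\cdot S=1$, $F$ is the fiber, and $E_1,E_2$ are the exceptional classes. Our form $\om$ is K\"ahler and satisfies
\begin{equation}\label{class}
\om(S)=\om(F)=1,\qquad \om(E_1)=\om(E_2)=\tfrac12 .
\end{equation}
In this case the theorem follows from two statements.

\begin{prop}\label{construction}
There are a K\"ahler form $\om$ on $M$ satisfying \eqref{class}, a Liouville domain $W\subset(M,\om)$, and a Hamiltonian loop $\gamma$ whose Hamiltonian is supported in the interior of $W$. The loop is contractible in the group of diffeomorphisms supported in the interior of $W$.
\end{prop}

\begin{prop}\label{detection}
The loop $\gamma$ constructed in the proof of Proposition \ref{construction} has infinite order in $\pi_1(\Symp(M,\om))$.
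\end{prop}

The compactly supported symplectomorphism groups of the Stein surfaces studied by Gromov \cite{Gr}, Seidel \cite{Se} and Evans \cite{Ev} have contractible components. Our construction shows that this does not persist in general.

\begin{cor}\label{stein}
There is a Stein domain of real dimension four whose completion $\widehat W$ has an element of infinite order in $\pi_1(\Symp_c(\widehat W))$.
\end{cor}

\begin{remark}
Loops supported in a Liouville domain can be shortened by rescaling \cite[\S 7.3]{Po}. The difficulty is to find one that survives in a closed manifold. We obtain $\gamma$ from a family of symplectic forms, as in Kronheimer \cite{Kr}, by moving the points that are blown up, as in K\k{e}dra \cite{Ke}. To detect it we blow down, in families, exceptional spheres that no tame almost complex structure can break. This technique is due to Lalonde and Pinsonnault \cite{LP}, and was applied to repeated blow-ups by Anjos and Pinsonnault \cite{AP}. We then use the fact that the $(-1)$--tori in the classes $S-F$ and $S-E_1-E_2$ would have zero area, and so cannot exist. The role of such tori was discovered by Shevchishin and Smirnov \cite{SS}, who used them to study $\pi_0(\Symp)$.

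The new point is that, for \emph{every} tame structure, the tori in the class $S$ sweep out a smooth surface $\Gamma$ in a product of two spheres, and the two blown-up points define a point off $\Gamma$. In the integrable case $\Gamma$ is the $(2,2)$--curve that appears in Fern\'andez Vargas's description \cite{FV} of the moduli of parabolic bundles on an elliptic curve. Our loop gives a class in $\pi_2$ of the complement of $\Gamma$ that is not fixed by $\pi_1$. An argument of Gottlieb \cite{Go} then concludes the proof, without any knowledge of the homotopy type of $\Symp(M,\om)$.
\end{remark}

{\bf Organization of the paper:} In Section \ref{se:surface} we describe the curves on the ruled surface and choose a sphere of tangent directions to blow up. Section \ref{se:loop} contains the proof of Proposition \ref{construction} and the computation of the Hofer norm. In Section \ref{se:tori} we study the $J$--holomorphic tori and prove Proposition \ref{detection}. Section \ref{se:remaining} treats the cases $n\geq3$ and Corollary \ref{stein}.

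\section{The ruled surface and a sphere of blow-ups}\label{se:surface}

\subsection{Curves on the symmetric square}

Let $\Lambda=2\Z+2i\Z$, $\Sigma=\C/\Lambda$ and $X=\Sym^2\Sigma$. The map $\{a,b\}\mapsto a+b$ makes $X$ a $\CP^1$--bundle over $\Sigma$, with fiber class $F$. For $s\in\Sigma$, the curve $S_s=\{\{s,b\}:b\in\Sigma\}$ is a section. These sections have a common class $S$, and
\[
S\cdot S=S\cdot F=1,\qquad F\cdot F=0,\qquad c_1(X)=\PD(2S-F).
\]
The spherical classes of $X$ are the multiples of $F$.

Let $f(t)=1/(\wp(t)-\wp(\frac12+i))$, where $\wp$ is the Weierstrass function of $\Lambda$. This is an even elliptic function of order two. The zeros of $f'$ are simple and are the points of $\Z+i\Z$. Put
\[
\Delta=\{|s-\tfrac12|<\tfrac34\},\qquad \D=\{|y|<\tfrac18\}.
\]
The zeros of $f'$ in $\Delta$ are $0$ and $1$, and $f(s\pm y)$ is finite for $s\in\Delta$ and $y\in\D$.

We identify $\D\times\CP^1$ with an open subset of $X$ by sending $(y,u)$, with $u=f(t)$, to $\{y+t,y-t\}$. The fibers in this chart are $F_y=\{y\}\times\CP^1$, and $S_s$ is the graph
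\begin{equation}\label{graph}
u=f(s-y).
\end{equation}
The next lemma is classical (see \cite{Su}). In this section a curve is reduced and irreducible.

\begin{lemma}\label{curves}
\begin{enumerate}
\item There is no curve in $X$ in the class $S-F$.
\item A curve in the class $2S-F$ meets $\D\times\CP^1$ in constant graphs $u=f(t)$ with $4t\in\Lambda$.
\item Every curve in the class $S$ is one of the $S_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibers of the map $X\to\CP^1$, $\{a,b\}\mapsto f(a-b)$, are supported on the curves $D_x=\{\{a,a+x\}:a\in\Sigma\}$. A general one meets $F$ four times and $S$ twice, so its class is $4S-2F$. This class is nef and $(S-F)\cdot(4S-2F)=-2$, which proves (1).

A curve in the class $2S-F$ has intersection number zero with $4S-2F$, so it is some $D_x$. We have $D_x\cdot F=4$ unless $x$ has order two. This gives (2).

Let $T$ be a curve in the class $S$. Its pull-back to $\Sigma\times\Sigma$ has square $2$, and has intersection number $1$ with $\{a\}\times\Sigma$ and with $\Sigma\times\{a\}$. A component dominating both factors would be the whole pull-back, and would be the graph of an automorphism. Such a graph has square $0$. So the components are horizontal or vertical, which proves (3).
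\end{proof}

\subsection{A sphere of tangent directions}

A pair $(s,v)\in\Delta\times\C$ determines the point $(0,f(s))\in F_0$ and the tangent line of slope $du/dy=v$ at that point. The sections of class $S$ through the point are $S_s$ and $S_{-s}$, with slopes $-f'(s)$ and $f'(s)$. Define
\[
\mathcal N=\{(s,v)\in\Delta\times\C: v\neq\pm f'(s)\}\setminus\{(s,0):4s\in\Lambda\}.
\]
By Lemma \ref{curves}, no curve in the class $S$ or $2S-F$ is tangent to a line belonging to $\mathcal N$.

\begin{lemma}\label{sphere}
There is a smooth map $S^2\to\mathcal N$, $z\mapsto(s(z),v(z))$, such that
\begin{enumerate}
\item $s^{-1}(0)$ consists of two regular points $z^\pm$, of local degrees $\pm1$;
\item the function $(v-f'(s))/(v+f'(s))$ has a continuous square root on $S^2$ that takes the value $\pm1$ at $z^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the projection of a round sphere onto the disc $|s-\frac12|\leq\frac23$. Each $j\in\{0,1\}$ has two regular preimages $z_j^\pm$, of local degrees $\pm1$. Near these four points, solve
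\[
1-e^{2\pi i\zeta}=2f'(s),\qquad \zeta(z_0^+)=\zeta(z_1^-)=0,\qquad \zeta(z_0^-)=\zeta(z_1^+)=1 .
\]
Since the zeros of $f'$ are simple, the four germs $\zeta$ have the same local degrees as $s$.

Choose disjoint discs $\mathcal D_0\supset\{z_0^+,z_1^-\}$ and $\mathcal D_1\supset\{z_0^-,z_1^+\}$ in $S^2$. In each disc the two local degrees cancel. Hence the germs extend to a smooth map $\zeta:\mathcal D_j\to\{|\zeta-j|<1\}$ that equals $\frac12$ near $\partial\mathcal D_j$ and takes the value $j$ only at the two marked points. Set $\zeta=\frac12$ elsewhere. Then
\[
\xi=\frac{2f'(s)}{1-e^{2\pi i\zeta}},\qquad \eta=e^{2\pi i\zeta}\xi
\]
are smooth nowhere vanishing functions on $S^2$, and $\xi-\eta=2f'(s)$. With $v=(\xi+\eta)/2$ we get $v+f'(s)=\xi$ and $v-f'(s)=\eta$. Properties (1) and (2) hold with $z^\pm=z_0^\pm$ and the square root $e^{\pi i\zeta}$.

Finally, a small perturbation supported away from the four points makes the map miss the finitely many points $(s,0)$ with $4s\in\Lambda$. It does not affect (1) or (2).
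\end{proof}

We fix this map, and write $s,v$ for $s(z),v(z)$. Let $p_z=(0,f(s))$. We use the holomorphic coordinates $(y,U)$ or $(y,w)$ centered at $p_z$, where
\begin{equation}\label{coords}
U=U_z=\frac{u-f(s-y)}{v+f'(s)},\qquad w=U-y .
\end{equation}
The section $S_s$ is $\{U=0\}$, and the curve $\{w=0\}$ has slope $v$ at $p_z$.

\subsection{An ample divisor}

Let $\widehat X_z$ be obtained by blowing up $p_z$, and then the point of the exceptional curve given by the direction $\{w=0\}$. The preimage of $S_s$ has three components: the proper transform $\widetilde S$ in the class $S-E_1$, a curve $C$ in the class $E_1-E_2$, and the last exceptional curve $E$ in the class $E_2$.

\begin{lemma}\label{ample}
The divisor $L=3\widetilde S+C$ is ample on $\widehat X_z$ for every $z\in S^2$.
\end{lemma}

\begin{proof}
We have $L\cdot\widetilde S=L\cdot C=1$ and $L\cdot L=4$. By the Nakai--Moishezon criterion, it suffices to show that no curve $T$ is disjoint from $\widetilde S\cup C$. Every component of a fiber meets $\widetilde S\cup C$, so such a $T$ would dominate $\Sigma$ and have arithmetic genus at least one.

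The equations $T\cdot C=T\cdot\widetilde S=0$ give
\[
[T]=(e+m)S-eF-m(E_1+E_2)
\]
for integers $e,m$, with $e+m=T\cdot F\geq1$. Then $T\cdot T=-e^2-m^2$ and $c_1(T)=-(e+m)$. The adjunction formula gives $e+m\geq e^2+m^2$, so $e,m\in\{0,1\}$. Thus $[T]$ is one of
\[
S-F,\qquad S-E_1-E_2,\qquad 2S-F-E_1-E_2 .
\]
The first is excluded by Lemma \ref{curves}. In the other two cases, the image of $T$ in $X$ is a curve in the class $S$ or $2S-F$ passing through $p_z$ with slope $v$. This contradicts $(s,v)\in\mathcal N$.
\end{proof}

\section{Construction of the loop}\label{se:loop}

All families in this section are smooth in $z\in S^2$, and the words ``near'' and ``small'' are meant uniformly in $z$. We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For real $\delta\geq0$, put
\[
\varphi_\delta=\tfrac12\log\big(|w|^2+|y(y-\delta)|^2\big)+|y|^2+|w|^2 .
\]
This function is strictly plurisubharmonic away from the points $(y,w)=(0,0)$ and $(\delta,0)$.

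\subsection{K\"ahler forms with a fixed singularity}

\begin{lemma}\label{forms}
There are K\"ahler forms $\Omega_z$ on $X\setminus\{p_z\}$ and functions $\rho_z$ on $X\setminus S_s$ such that
\begin{enumerate}
\item $[\Omega_z]=\PD(S)$ in $H^2(X\setminus\{p_z\};\R)=H^2(X;\R)$;
\item $\Omega_z=dd^c\rho_z$ on $X\setminus S_s$, and $\rho_z\to+\infty$ along $S_s\setminus\{p_z\}$;
\item near $p_z$ we have $\Omega_z=dd^c\varphi_0$ and $\rho_z=\varphi_0-\log|U|^2-c$, for a constant $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{ample}, the bundle $\mathcal O(L)$ has a Hermitian metric of positive curvature on each $\widehat X_z$. Positivity is an open and convex condition on the logarithm of the metric, so a partition of unity on $S^2$ gives a smooth family of such metrics. Choose also a smooth family of metrics on $\mathcal O(E)$. Let $\sigma_L,\sigma_E$ be the canonical sections, and set
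\[
\rho'_z=-\tfrac13\log\|\sigma_L\|^2+\epsilon\log\|\sigma_E\|^2 .
\]
For small $\epsilon>0$, the form $dd^c\rho'_z$ extends to a K\"ahler form $\kappa_z$ on $\widehat X_z$. Its restriction to $X\setminus\{p_z\}$ has class $\PD(S)$.

Let $V=\{|y|^2+|w|^2<\frac1{100}\}$ and $\psi_z=\rho'_z+\log|U|^2$. On $\widehat X_z$ the function $U$ has divisor $\widetilde S+C+E$. Hence $\psi_z$ is smooth and strictly plurisubharmonic on $\overline V\setminus\{p_z\}$. In terms of local equations $x_C,x_E$ for $C$ and $E$,
\[
\psi_z=\tfrac23\log|x_C|^2+(1+\epsilon)\log|x_E|^2+O(1).
\]
The ideal $(w,y^2)$ pulls back to the ideal of $C+2E$, so
\[
\varphi_0=\tfrac12\log|x_C|^2+\log|x_E|^2+O(1).
\]
It follows that $\psi_z-\varphi_0\to-\infty$ at $p_z$, uniformly in $z$.

Choose $c$ so that $\varphi_0-c<\psi_z-1$ near $\partial V$. Let $\bar\psi_z$ be the regularized maximum of $\psi_z$ and $\varphi_0-c$ \cite[Chapter I, Lemma 5.18]{De}. It is smooth and strictly plurisubharmonic on $V\setminus\{p_z\}$. It equals $\psi_z$ near $\partial V$, and $\varphi_0-c$ near $p_z$. Extend $\bar\psi_z-\psi_z$ by zero outside $V$, and define
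\[
\Omega_z=\kappa_z+dd^c(\bar\psi_z-\psi_z),\qquad \rho_z=\rho'_z+\bar\psi_z-\psi_z .
\]
These have the required properties.
\end{proof}

\subsection{Normalization along the section}

Fix a base point $z_*\in S^2$, and write $p$, $S_*$, $\Omega$, $\rho$ for $p_{z_*}$, $S_{s(z_*)}$, $\Omega_{z_*}$, $\rho_{z_*}$. Let $c_z$ be the fiber-preserving biholomorphism of $\D\times\CP^1$ defined by $U_z\circ c_z=U_{z_*}$. Let $J$ denote the complex structure of $X$.

\begin{lemma}\label{normalization}
There are diffeomorphisms $g_z$ of $X$, a compact set $K\subset X\setminus S_*$, and $1$--forms $\mu_z$ supported in $K$, such that $g_{z_*}=\id$, $\mu_{z_*}=0$, $g_z=c_z$ near $p$, and
\[
g_z^*\Omega_z=\Omega+d\mu_z .
\]
\end{lemma}

\begin{proof}
Call a diffeomorphism of $X$ a gauge transformation if it maps each fiber biholomorphically to itself. The group $\PGL(2,\C)$ acts transitively on $\CP^1$, and $\Delta$ is contractible. By homotopy lifting, there is a smooth family of gauge transformations $k_s$, $s\in\Delta$, with $k_s(S_*)=S_s$ and $k_{s(z_*)}=\id$.

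Over $\D$, the maps $k_{s(z)}^{-1}c_z$ preserve $S_*$. They define a map from $S^2\times\D$ to the stabilizer of a point of $\CP^1$ in $\PGL(2,\C)$. This stabilizer is homotopy equivalent to a circle, so the map is null-homotopic relative to $\{z_*\}\times\D$. Using the null-homotopy to cut it off near $\partial\D$, we get gauge transformations $h_z$ with $h_{z_*}=\id$, $h_z(S_*)=S_{s(z)}$, and $h_z=c_z$ near $F_0$.

The map $h_z$ is holomorphic on $S_*$ and on every fiber, so $dh_z$ is complex linear at the points of $S_*$. Therefore $h_z^*\Omega_z$ tames $J$ along $S_*\setminus\{p\}$. It agrees with $\Omega$ near $p$ and has the same class. So $h_z^*\Omega_z=\Omega+d\nu_z$, where $\nu_z$ vanishes near $p$ and $\nu_{z_*}=0$.

For $t\in[0,1]$, the forms $\Omega_{z,t}=\Omega+t\,d\nu_z$ also tame $J$ along $S_*\setminus\{p\}$. Hence they are symplectic near $S_*\setminus\{p\}$ and positive on it. Choose functions $G_{z,t}$ that vanish on $S_*$, near $p$, and for $z=z_*$, such that $\nu_z-dG_{z,t}$ annihilates the $\Omega_{z,t}$--orthogonal complement of $TS_*$. The vector field $Z_{z,t}$ defined near $S_*$ by
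\[
\iota_{Z_{z,t}}\Omega_{z,t}=-(\nu_z-dG_{z,t})
\]
is then tangent to $S_*$ and vanishes near $p$. Cut it off away from $S_*$, and let $m_z$ be its time-one flow. By Moser's argument, $g_z=h_z\circ m_z$ satisfies $g_z^*\Omega_z=\Omega$ near $S_*$.

The form $g_z^*\Omega_z-\Omega$ is exact on $X$ and vanishes near $S_*$. Since $H^1(X)\to H^1(S_*)$ is onto, the map $H^2(X,S_*)\to H^2(X)$ is injective. So this form has a primitive $\mu_z$ that vanishes near $S_*$, and $\mu_z$ can be chosen to depend linearly on it.
\end{proof}

\subsection{The manifold and the Liouville domain}

From now on $(y,w)$ are the coordinates \eqref{coords} for $z=z_*$. Choose a ball $V'$ centered at $p$, with closure disjoint from $K$, on which $g_z=c_z$ and Lemma \ref{forms}(3) holds. For small $\delta\geq0$, let $M^\delta$ be obtained from $X$ by replacing $V'$ with
\[
\big\{(y,w,[\alpha:\beta])\in V'\times\CP^1:\ \alpha w=\beta\,y(y-\delta)\big\}.
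\]
For $\delta>0$ this is the blow-up of $X$ at $p$ and at the point $q$ with $(y,w)=(\delta,0)$. The surface $M^0$ has a single singular point, the node $y=w=\alpha=0$.

Let $\chi$ be a cut-off function supported in $V'$ and equal to $1$ near $p$, and set
\[
\om^\delta=\Omega+dd^c\big(\chi\,(\varphi_\delta-\varphi_0)\big).
\]
Where $\chi=1$, this is the restriction of the K\"ahler form
\[
dd^c\big(\tfrac12\log(|\alpha|^2+|\beta|^2)+|y|^2+|w|^2\big)
\]
of $V'\times\CP^1$. On the rest of $X$ it converges smoothly to $\Omega$ as $\delta\to0$. So for small $\delta$ it is a K\"ahler form on the smooth locus of $M^\delta$. For $\delta>0$ both exceptional curves have area $\frac12$, and Lemma \ref{forms}(1) gives
\[
[\om^\delta]=\PD\big(S-\tfrac12E_1-\tfrac12E_2\big).
\]
This is \eqref{class}.

\begin{lemma}\label{liouville}
For small $\delta>0$ there is a Liouville domain $W\subset(M^\delta,\om^\delta)$ that contains $K$ in its interior and is Liouville homotopic to a Stein domain.
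\end{lemma}

\begin{proof}
Let $\overline S\subset M^0$ be the closure of $S_*\setminus\{p\}$. It meets the curve $\{y=w=0\}$ only at the node. In the chart $\alpha=1$ we have $w=\beta y^2$, and
\[
\rho=\tfrac12\log(1+|\beta|^2)-\log|1+\beta y|^2+|y|^2+|w|^2-c .
\]
So $\rho$ extends smoothly over $M^0\setminus\overline S$, with $dd^c\rho=\om^0$. In the chart $\beta=1$ we have $\alpha w=y^2$, and hence $U^2=w(\alpha+2y+w)$. Near the node this gives
\[
\rho=-\log|\alpha+2y+w|+O(1),
\]
which tends to $+\infty$. Thus $\rho$ is an exhausting strictly plurisubharmonic function on the smooth surface $M^0\setminus\overline S$. Let $W_0$ be a regular sublevel set that contains $K$ in its interior. It is a Stein domain with Liouville form $\lambda^0=d^c\rho$.

The surfaces $M^\delta$ form a smooth family away from the node, and a product family near $K$. So there are embeddings $j_\delta:W_0\to M^\delta$, smooth in $\delta$ and equal to the identity near $K$, such that $j_0$ is the inclusion. The forms $j_\delta^*\om^\delta$ converge smoothly to $d\lambda^0$. For $\delta>0$ the class $2[j_\delta^*\om^\delta]$ is integral, and it tends to $0$. Hence it vanishes for small $\delta$.

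We can therefore choose primitives $\lambda^\delta$ of $j_\delta^*\om^\delta$ that depend smoothly on $\delta$ and start at $\lambda^0$. For small $\delta$ their Liouville vector fields point out of $W_0$. Take $W=j_\delta(W_0)$.
\end{proof}

We fix $\delta>0$ small enough for Lemma \ref{liouville} and for Lemma \ref{lifts} below. Write $(M,\om)=(M^\delta,\om^\delta)$, and let $\lambda$ be the Liouville form on $W$. The structures $g_z^*J$ agree with $J$ on $V'$, so they lift to complex structures $J_z$ on $M$. The forms
\begin{equation}\label{family}
\om_z=\om+d\mu_z
\end{equation}
are K\"ahler for $J_z$. The map $g_z$ identifies $(M,J_z)$ with the blow-up of $X$ at the two points whose $(y,u)$--coordinates are
\begin{equation}\label{points}
p_z=\big(0,f(s)\big),\qquad q_z=\big(\delta,\ f(s-\delta)+\delta\,(v+f'(s))\big).
\end{equation}

\subsection{The loop and its Hofer norm}\label{ss:loop}

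\begin{proof}[Proof of Proposition \ref{construction}]
Choose a smooth map $\theta_1:[0,1]^2\to S^2$ that equals $z_*$ near the boundary and has degree one. Write $\mu_{\tau,t}$ and $\om_{\tau,t}$ for the forms at $z=\theta_1(\tau,t)$. For each $t$, let $\tau\mapsto\Phi_{\tau,t}$ be the isotopy generated by the vector field $Z_{\tau,t}$ given by
\[
\iota_{Z_{\tau,t}}\om_{\tau,t}=-\partial_\tau\mu_{\tau,t}.
\]
It is supported in $K$ and satisfies $\Phi_{\tau,t}^*\om_{\tau,t}=\om$. It is the identity when $\tau$ is near $0$ or $t$ is near $0$ or $1$. Hence
\[
\gamma_t=\Phi_{1,t}
\]
is a loop of symplectomorphisms of $\om$, and $\Phi$ contracts it through diffeomorphisms supported in $K$.

On $W$ we have
\[
\partial_\tau\,\Phi_{\tau,t}^*(\lambda+\mu_{\tau,t})=d\,\Phi_{\tau,t}^*\big((\lambda+\mu_{\tau,t})(Z_{\tau,t})\big).
\]
So $\gamma_t^*\lambda-\lambda=dG_t$, with $G_t$ supported in $K$. Let $Z_t$ be the vector field generating $\gamma_t$. Differentiating in $t$ gives $\iota_{Z_t}\om=dH_t$, where $H_t=\dot G_t\circ\gamma_t^{-1}-\lambda(Z_t)$ is supported in $K$.
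\end{proof}

\begin{lemma}\label{rescale}
Let $W$ be a Liouville domain in a closed symplectic manifold of the same dimension. If a loop $\gamma$ is generated by a Hamiltonian $H_t$ supported in the interior of $W$, then $\|\gamma\|=0$.
\end{lemma}

\begin{proof}
For $a\geq0$, let $\phi_a:W\to W$ be the Liouville flow at time $-a$, so that $\phi_a^*\om=e^{-a}\om$. The loop $\gamma^a_t=\phi_a\gamma_t\phi_a^{-1}$, extended by the identity, is generated by $e^{-a}H_t\circ\phi_a^{-1}$, extended by zero. These loops form a homotopy starting at $\gamma$, and the length of $\gamma^a$ is $e^{-a}$ times that of $\gamma$.
\end{proof}

\section{$J$--holomorphic tori and the order of the loop}\label{se:tori}

\subsection{The complement of a $(2,2)$--curve}

Let $Q=F_0\times F_\delta=\CP^1\times\CP^1$, with coordinates $(u,u')$. By \eqref{graph}, the pairs of points of $Q$ that lie on a common section $S_t$ form the curve
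\[
\Gamma=\{(f(t),f(t-\delta)):t\in\Sigma\}.
\]
It is smooth, since $2\delta\notin\Lambda$, and has bidegree $(2,2)$. Let $Y=Q\setminus\Gamma$. The double cover of $Q$ branched along $\Gamma$ restricts to a connected unbranched double cover $\widetilde Y\to Y$. Denote its deck transformation by $\jmath$. Using \eqref{points}, define $\sigma:S^2\to Q$ by $\sigma(z)=(p_z,q_z)$.

\begin{lemma}\label{lifts}
For small $\delta>0$, the image of $\sigma$ lies in $Y$. Moreover, if $\theta:S^2\to S^2$ has non-zero degree, then the two lifts of $\sigma\circ\theta$ to $\widetilde Y$ are not homotopic.
\end{lemma}

\begin{proof}
Let $P(u,u')$ be the equation of $\Gamma$, so that $\widetilde Y$ is given in affine coordinates by $r^2=P(u,u')\neq0$. For $s\in\Delta$, the points of $\Gamma$ over $u=f(s)$ have the finite coordinates $u'=f(s\mp\delta)$. Since $\Delta$ is simply connected, we can write
\[
P(f(s),u')=R(s)^2\,\xi_\delta\,\eta_\delta,\qquad \xi_\delta=u'-f(s-\delta),\qquad \eta_\delta=u'-f(s+\delta),
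\]
with $R$ holomorphic and nowhere zero on $\Delta$. Along $\sigma$ we have
\[
\xi_\delta=\delta\,(v+f'(s)),\qquad \eta_\delta=\delta\,\big(v-f'(s)+O(\delta^2)\big).
\]
For small $\delta$ neither function vanishes, so $\sigma$ takes values in $Y$. Since $f$ is even, $\xi_\delta=\eta_\delta$ at $z^\pm$. By Lemma \ref{sphere}(2) and continuity in $\delta$, the quotient $\eta_\delta/\xi_\delta$ has a continuous square root with value $\pm1$ at $z^\pm$. Define a lift $\tilde\sigma$ of $\sigma$ by
\[
r=R(s)\,\xi_\delta\,\sqrt{\eta_\delta/\xi_\delta}.
\]

The line $\{u=f(0)\}$ meets $\Gamma$ in a single point, so its intersection $\ell$ with $Y$ is a properly embedded copy of $\C$. The preimage of $\ell$ in $\widetilde Y$ has two components
\[
\ell^\pm:\quad u=f(0),\qquad r=\pm R(0)\,(u'-f(\delta)),
\]
which are exchanged by $\jmath$. On $\Delta$, the function $f-f(0)$ vanishes only at $0$, and there to order two. So $\sigma$ meets $\ell$ only at $z^\pm$, with local intersection numbers $\pm2$ by Lemma \ref{sphere}(1). As $\tilde\sigma(z^\pm)\in\ell^\pm$, we obtain
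\[
\tilde\sigma\cdot\ell^+=2,\qquad (\jmath\circ\tilde\sigma)\cdot\ell^+=\tilde\sigma\cdot\ell^-=-2 .
\]
The intersection number with $\ell^+$ is a homotopy invariant of maps $S^2\to\widetilde Y$. On the two lifts of $\sigma\circ\theta$ it takes the values $\pm2\deg\theta$.
\end{proof}

\subsection{Blowing down in families}\label{ss:blowdown}

We use positivity of intersections, the adjunction formula and the contractibility of the space of tame almost complex structures (see \cite{Gr,MS}). We also need the following two results about closed almost complex 4--manifolds.

\begin{itemize}
\item[(C)] \emph{Compactness} \cite{Gr,Hu}. Let $J_n\to J_\infty$ smoothly. A sequence of closed $J_n$--holomorphic curves of fixed genus and bounded area has a subsequence converging to a stable $J_\infty$--holomorphic map of the same arithmetic genus and homology class. If the domain of the limit is smooth, the convergence is smooth.
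\item[(T)] \emph{Automatic transversality} \cite{HLS}. If $T$ is a closed embedded holomorphic curve with $c_1(T)\geq1$, its normal Cauchy--Riemann operator is surjective. A non-zero element of the kernel has isolated zeros of positive index, so it has at most $T\cdot T$ zeros.
\end{itemize}

\begin{lemma}\label{exceptional}
For every $\om$--tame almost complex structure on $M$, each of the classes $E_1$, $E_2$, $F-E_1$, $F-E_2$ is represented by a unique embedded holomorphic sphere. These spheres depend smoothly on the structure.
\end{lemma}

\begin{proof}
The four classes are represented by exceptional curves of $J_{z_*}$, so their Gromov--Witten invariants are non-zero. Hence each is represented by a stable rational curve for every tame structure. Its area is $\frac12$, the least positive value of $\om$ on $H_2(M;\Z)$. So the curve has a single component, which is simple. It is embedded by adjunction and unique by positivity of intersections. Smooth dependence follows from (T).
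\end{proof}

From here to the end of the section we assume, for a contradiction, that $\gamma^N$ is contractible in $\Symp(M,\om)$ for some $N\geq1$.

Let $\theta(\tau,t)=\theta_1(\tau,Nt\bmod1)$, regarded as a map $S^2=[0,1]^2/\partial\to S^2$ of degree $N$. The construction of Section \ref{ss:loop}, applied to $\theta$, gives diffeomorphisms $\Phi_{\tau,t}$ that end at the loop $\gamma^N$. Let $\gamma_{\tau,t}$ be a smooth based homotopy in $\Symp(M,\om)$ from the constant loop to $\gamma^N$, stationary near the boundary of the square. Then $\Psi_{\tau,t}=\Phi_{\tau,t}\circ\gamma_{\tau,t}^{-1}$ is the identity near the boundary. We thus have a smooth family of diffeomorphisms $\Psi_b$, $b\in S^2$, isotopic to the identity, with
\[
\Psi_b^*\om_{\theta(b)}=\om .
\]
The structures $I_b=\Psi_b^*J_{\theta(b)}$ are $\om$--tame. Extend them to a smooth family of $\om$--tame structures $I_b$ parametrized by the closed 3--ball $B$. Let $C_i(b)$ be the $I_b$--holomorphic sphere in the class $E_i$. Let $C_i$ be the exceptional curve of $M\to X$ in the same class.

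\begin{lemma}\label{integrable}
After changing $I_b$ for $b$ in the interior of $B$, we may assume that there are smooth families of holomorphic embeddings $e_{i,b}$ of a neighborhood of $C_i\subset(M,J_{z_*})$ into $(M,I_b)$, with $e_{i,b}(C_i)=C_i(b)$, and with $e_{i,b}=\Psi_b^{-1}$ for $b\in\partial B$.
\end{lemma}

\begin{proof}
All the $J_z$ agree near $C_i$, so $\Psi_b^{-1}$ is such an embedding for $b\in\partial B$.

Consider pairs consisting of a biholomorphism $C_i\to C_i(b)$ and a smooth complex linear isomorphism of the normal bundles covering it. They form a bundle over $B$. Its fiber is itself fibered over $\PGL(2,\C)$ with fiber $C^\infty(S^2,\C^*)$, and so has trivial $\pi_2$. Hence the section given by $\Psi_b^{-1}$ over $\partial B$ extends over $B$. Lifting the normal isomorphism to a complex linear map $TM|_{C_i}\to TM|_{C_i(b)}$ is a contractible choice. So is realizing this map as the derivative of a tubular neighborhood embedding. We obtain smooth embeddings $e_{i,b}$ that extend the given ones and have complex linear derivative along $C_i$.

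The structures $(e_{i,b})_*J_{z_*}$ and $I_b$ agree on $TM|_{C_i(b)}$, so both are tame near $C_i(b)$. The Cayley transform identifies the tame structures at a point with a convex set. We use it to interpolate, in thin neighborhoods of the disjoint spheres $C_1(b)$ and $C_2(b)$, from the first structure near the sphere to the second away from it. The result is tame, and nothing changes for $b\in\partial B$.
\end{proof}

Blow down $C_1(b)$ and $C_2(b)$ using the charts $e_{i,b}$. This gives a smooth bundle of almost complex manifolds $X_b$ over $B$, with points $p_1(b),p_2(b)$ near which the structure is integrable. The sphere in the class $F-E_i$ meets $C_i(b)$ once transversally and misses the other exceptional sphere. It descends to an embedded holomorphic sphere $F_i(b)\subset X_b$ in the class $F$, passing through $p_i(b)$. The spheres $F_1(b)$ and $F_2(b)$ are disjoint, because $(F-E_1)\cdot(F-E_2)=0$.

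For $b\in\partial B$, the map $g_{\theta(b)}\circ\Psi_b$ induces a biholomorphism
\begin{equation}\label{boundary}
\big(X_b,\,F_1(b),\,F_2(b),\,p_1(b),\,p_2(b)\big)\cong\big(X,\,F_0,\,F_\delta,\,p_{\theta(b)},\,q_{\theta(b)}\big).
\end{equation}
In particular, for all $b\in B$ the spherical classes of $X_b$ are the multiples of $F$, and $c_1(S)=1$.

\subsection{The tori in the class $S$}

A non-constant holomorphic map from a closed Riemann surface to $X_b$, in a class $A$, lifts to an $I_b$--holomorphic map to $M$. The lift has class $A-m_1E_1-m_2E_2$, where $m_i\geq0$, and $m_i>0$ exactly when the image contains $p_i(b)$. Since the lift has positive area,
\begin{equation}\label{area}
\om(A)>\tfrac12(m_1+m_2).
\end{equation}

Let $\Tt_b$ be the space of unparametrized holomorphic maps from smooth curves of genus one to $X_b$ in the class $S$. They are simple because $S$ is primitive. They are embedded by the adjunction formula, since $S\cdot S=c_1(S)$.

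\begin{lemma}\label{moduli}
The union $\Tt=\bigcup_{b\in B}\Tt_b$ is a compact manifold, and $\Tt\to B$ is a submersion with two-dimensional fibers.
\end{lemma}

\begin{proof}
The normal operator of a torus in $\Tt_b$ has index $2$ and is surjective by (T). So only compactness needs proof.

The lifts of the tori to $M$ have $\om$--area at most $1$, and the blow-down maps are uniformly Lipschitz. Hence the tori have bounded area, and (C) applies. Consider a limiting stable map. By \eqref{area}, each of its non-constant spherical components represents a positive multiple of $F$. Since $S$ is not spherical, there is a component of genus one. It represents $S-kF$ with $k\geq0$, where $kF$ is the total class of the spheres. By \eqref{area} we have $1-k>0$, so $k=0$. Any remaining components would form trees of constant spheres, which stability forbids. So the limit lies in $\Tt$.
\end{proof}

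Since $S\cdot F=1$, each $T\in\Tt_b$ meets $F_i(b)$ once, transversally. We get a smooth map
\[
\ev_b:\Tt_b\to Q_b=F_1(b)\times F_2(b),\qquad T\mapsto\big(T\cap F_1(b),\,T\cap F_2(b)\big).
\]

\begin{lemma}\label{embedding}
The map $\ev_b$ is an embedding, and its image $\Gamma_b$ does not contain the point $(p_1(b),p_2(b))$.
\end{lemma}

\begin{proof}
Two tori with the same image under $\ev_b$ share two distinct points. As $S\cdot S=1$, they coincide.

A tangent vector to $\Tt_b$ at $T$ is an element of the kernel of the normal operator. Since $T$ is transverse to the $F_i(b)$, this element is annihilated by $d\,\ev_b$ exactly when it vanishes at both intersection points. By (T), it is then zero. So $\ev_b$ is an injective immersion of a compact surface.

Finally, $\om(S)=1$, so by \eqref{area} no torus in $\Tt_b$ contains both $p_1(b)$ and $p_2(b)$.
\end{proof}

\subsection{Proof of Proposition \ref{detection}}

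By Lemmas \ref{moduli} and \ref{embedding}, the pairs $(Q_b,\Gamma_b)$ form a smooth bundle of pairs of closed manifolds over $B$. So the complements $Y_b=Q_b\setminus\Gamma_b$ form a trivial bundle, with the section $b\mapsto(p_1(b),p_2(b))$.

For $b\in\partial B$, Lemma \ref{curves}(3) shows that \eqref{boundary} identifies $Y_b$ with $Y$. Under this identification the section becomes $\sigma\circ\theta$.

Choose a trivialization over $B$ that agrees with \eqref{boundary} at one point $b_0\in\partial B$. In it, the section is a map $\mathbf n:B\to Y$. Over $\partial B$, the two trivializations differ by a family of diffeomorphisms $A_b$ of $Y$ with $A_{b_0}=\id$. Thus
\[
\sigma(\theta(b))=A_b(\mathbf n(b)),\qquad b\in\partial B .
\]
Since $\mathbf n$ extends over $B$, the map $\sigma\circ\theta$ is homotopic to $b\mapsto A_b(y_0)$, where $y_0=\mathbf n(b_0)$.

As $\partial B$ is simply connected, the family $A_b$ lifts to a continuous family of maps $\widetilde A_b:\widetilde Y\to\widetilde Y$ with $\widetilde A_{b_0}=\id$. Let $\tilde y_0$ be a point over $y_0$. The two lifts of $b\mapsto A_b(y_0)$ are
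\[
b\mapsto\widetilde A_b(\tilde y_0)\qquad\text{and}\qquad b\mapsto\widetilde A_b(\jmath\,\tilde y_0).
\]
A path from $\tilde y_0$ to $\jmath\,\tilde y_0$ in the connected space $\widetilde Y$ gives a homotopy between them. By homotopy lifting, the two lifts of $\sigma\circ\theta$ are also homotopic. Since $\deg\theta=N\neq0$, this contradicts Lemma \ref{lifts}. Hence no power $\gamma^N$ with $N\geq1$ is contractible in $\Symp(M,\om)$. \qed

\section{Further blow-ups and the Stein domain}\label{se:remaining}

\subsection{Proof of Theorem \ref{main}}

For $n=2$ the theorem follows from Propositions \ref{construction} and \ref{detection} and Lemma \ref{rescale}.

For $n\geq3$ we argue by induction, using Lemmas 2.3 and 2.4 of \cite{LP}. Let $\widetilde M$ be the blow-up of a closed symplectic 4--manifold $M'$ at a ball, with exceptional class $E$. Suppose that the space of embeddings of the ball in $M'$ is connected. Suppose also that, for every tame structure, $E$ has an embedded representative and no reducible one. Those lemmas state that the subgroup of symplectomorphisms acting $\mathrm U(2)$--linearly near the exceptional sphere includes, as a homotopy equivalence, into the group of symplectomorphisms of $\widetilde M$ preserving $E$. Blowing down identifies this subgroup with a subgroup of $\Symp(M')$. For blow-ups of ruled surfaces, the connectedness hypothesis holds by McDuff \cite{Mc1}.

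Put $\om_2=\om$ and $\epsilon_2=\frac12$. Define $(M_n,\om_n)$ by blowing up $(M_{n-1},\om_{n-1})$ at a ball disjoint from $W$, of capacity $\epsilon_n=\epsilon_{n-1}/k_n$, where $k_n$ is a large integer. The periods of $\om_n$ lie in $\epsilon_n\Z$. So the new exceptional class has the least positive area, and the proof of Lemma \ref{exceptional} shows that it never degenerates.

The domain $W$ embeds in $M_n$, and $\gamma$ extends by the identity. Statements (1) and (3) follow from Lemma \ref{rescale} and Proposition \ref{construction}. The loop $\gamma$ is the identity near the new exceptional sphere. If $\gamma^N$ were contractible in $\Symp(M_n,\om_n)$, the result just quoted would make it contractible in $\Symp(M_{n-1},\om_{n-1})$. This proves (2) by induction. \qed

\subsection{Proof of Corollary \ref{stein}}

By Lemma \ref{liouville} and \cite[Proposition 11.8]{CE}, the completion $\widehat W$ of $(W,\lambda)$ is symplectomorphic to the completion of a Stein domain. Suppose that $\gamma^N$ bounds a disc in $\Symp_c(\widehat W)$ for some $N\geq1$. The supports of the maps in this disc lie in one compact set. Conjugating by the Liouville flow $\phi_a$, with $a$ large, we obtain a disc of symplectomorphisms supported in the interior of $W\subset M$. Its boundary is $(\gamma^a)^N$, which is homotopic to $\gamma^N$ in $\Symp(M,\om)$. This contradicts Proposition \ref{detection}. \qed

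\end{document}
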